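# Vertex operator algebras of class $\mathcal S^8$: a characterization of the moonshine module by its symmetry

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $V=\bigoplus_{n\ge0}V_n$ be a complex vertex operator algebra (VOA) of central charge $c$, with $V_0=\mathbb C\mathbf 1$ and $V_1=0$. Its Griess algebra is $B=V_2$, with product $ab=a_{(1)}b$ and form $(a|b)\mathbf 1=a_{(3)}b$. Let $V_\omega$ be the Virasoro subalgebra. Following Matsuo [Ma], $V$ is *of class* $\mathcal S^n$ if every $\operatorname{Aut}V$-invariant vector of weight at most $n$ lies in $V_\omega$. Put
$$\Delta=(2c-1)(5c+22)(7c+68),\qquad E=(3c+46)(5c+3).$$

**Standing assumptions.** The form on $B$ is nondegenerate, $\dim B\ge2$, and $c\Delta E\neq0$. The last condition is part of Matsuo's convention for class $\mathcal S^8$. We do not assume simplicity, rationality, $C_2$-cofiniteness or unitarity, nor that $\operatorname{Aut}V$ is finite or reductive.

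Let $W=\omega^\perp\subset B$, let $p=\dim W$, and let $x_1,\dots,x_p$ be an orthonormal basis of $W$. The *Casimir vectors* are $\kappa_n=\sum_i (x_i)_{(3-n)}x_i\in V_n$. Write $(C_n)$ for the condition that $\kappa_j\in V_\omega$ for all $j\le n$. Class $\mathcal S^n$ implies $(C_n)$.

### Previous results

Matsuo proved Norton-type formulae for the trace of $m\le5$ multiplication operators on $B$ when $V$ is of class $\mathcal S^{2m}$ [Ma, Theorem 2.1]. The moonshine module $V^\natural$ is of class $\mathcal S^{11}$ [Ma, §1.3]. In the converse direction, [Ma, Theorem 3.2] states that class $\mathcal S^8$, together with an idempotent of central charge different from $0$ and $c$, forces $c=24$ and $\dim B=196884$.

Höhn [H] obtained $c=24$ for conformal $8$-designs, with $V^\natural$ as the only known example. Tuite [T1, T2] and Tuite–Van [TV] showed, for simple $V$, that $(C_6)$ determines $p$ and the character from $c$. They also obtained irreducibility results for $W$ when it is completely reducible under $\operatorname{Aut}V$. These results do not determine the algebra $B$, the group, or the VOA. A classification is known in the different case $V_1\ne0$ [MMS].

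The characterizations of $V^\natural$ that I know assume that specific structure of $V^\natural$ is already present. Examples are its Griess algebra [DGL], a Virasoro frame [LY], two orthogonal Ising vectors [ALY], or the Monster as automorphism group [CLS].

### New results

**Theorem A.** *$V$ is of class $\mathcal S^8$ if and only if*
$$V\cong V^\natural\qquad\text{or}\qquad V\cong L(-\tfrac{22}5,0)\otimes L(-\tfrac{22}5,0).$$

The number $8$ is optimal, since the even part of the shorter moonshine module is of class $\mathcal S^7$ [H, §2].

The second algebra has $c=-44/5$ and $\dim B=2$. This pair solves both equations for $\dim B$ in [Ma, §3.1] but is omitted from the list of solutions there. It is therefore an exception to Theorem 3.2 as stated in the arXiv version of [Ma]. Matsuo's positive definite Corollary 3.3 is unaffected.

At $c=24$ less symmetry suffices. Let $G$ be the group of isometric automorphisms of the algebra $B$. It fixes $\omega$ and acts faithfully on $W$.

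**Theorem B.** *Suppose $c=24$ and $(C_6)$ holds.*

1. *$G$ is finite.*
2. *$V\cong V^\natural$ if and only if $G$ acts irreducibly on $W$.*

*Moreover, $V^\natural$ is the only VOA of class $\mathcal S^6$ with $c=24$.*

**Corollary C.**

1. *Class $\mathcal S^8$ implies class $\mathcal S^{10}$. Hence all five trace formulae of [Ma, Theorem 2.1] hold for class $\mathcal S^8$, and for class $\mathcal S^6$ when $c=24$.*
2. *Let $V$ be a holomorphic $C_2$-cofinite VOA of CFT type with $c=24$ and $V_1=0$. If $G$ acts irreducibly on $W$, then $V\cong V^\natural$.*

Part 2 is the Frenkel–Lepowsky–Meurman uniqueness conjecture under an irreducibility hypothesis. The unrestricted conjecture is not proved here.

The proof studies an operator $\Phi$ on $W\otimes W$ built from the product of $B$. Its eigenvalues rule out derivations of $B$. Congruences for its traces then force $G$ to have a simple normal subgroup acting irreducibly. The classification of finite simple groups identifies this subgroup as the Monster $\mathbb M$. We finish with the following theorem.

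**Theorem [DGL, Theorem 2].** *Let $V$ be a simple VOA with $c=24$ and $V_1=0$. If $V_2\cong V_2^\natural$ as algebras and $\dim V_n\le\dim V_n^\natural$ for $n\ge3$, then $V\cong V^\natural$.*

Sections 2 and 3 use the Casimir and correlation function methods of [Ma, T1, T2, TV]. We include proofs because we need explicit constants and do not assume simplicity.

## 2. Casimir vectors

For $v\in V_k$ write $v_n=v_{(n+k-1)}$ and $o(v)=v_0$. The form on $B$ extends to a symmetric invariant form on $V$, whose radical is the unique maximal ideal [Li]. For $a\in B$, the adjoint of $a_n$ is $a_{-n}$. Let $P_h$ be the space of primary vectors of weight $h$, so that $P_2=W$.

For $a,b\in W$ we have $[L_k,a_n]=(k-n)a_{n+k}$ and
$$[a_m,b_n]=(a_{(0)}b)_{m+n}+(m+1)(ab)_{m+n}+\tbinom{m+1}3(a|b)\delta_{m+n,0}.\tag{1}$$

Let $\tau$ be the flip of $W\otimes W=S^2W\oplus\Lambda^2W$. Put $I=\sum x_i\otimes x_i$ and $\operatorname{tr}X=(X|I)$. For a tensor $X=\sum a\otimes b$ and $e\in W$, put $X[e]=\sum(e|a)b$. Define
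$$m_n:W\otimes W\to V_n,\qquad m_n(a\otimes b)=a_{2-n}b .$$
Then $\kappa_n=m_nI$ and $m_0X=(\operatorname{tr}X)\mathbf 1$. The Virasoro commutator and skew symmetry give
$$L_km_n=(n+k-2)m_{n-k}\quad(k\ge1),\qquad m_n=\sum_{j\ge0}\frac{(-1)^{n+j}}{j!}L_{-1}^j\,m_{n-j}\tau .\tag{2}$$

Write $[n_1,\dots,n_k]=L_{-n_1}\cdots L_{-n_k}\mathbf 1$ for $n_1\ge\dots\ge n_k\ge2$. Since $c\Delta E\ne0$, the Kac determinant shows that these vectors have nonsingular Gram matrix in weights at most $8$. Hence there are unique $\lambda_n\in (V_\omega)_n$, for $n\le8$, with
$$\lambda_0=\mathbf 1,\qquad L_k\lambda_n=(n+k-2)\lambda_{n-k}\quad(k\ge1).$$
They are the orthogonal projections of $\kappa_n/p$. If $m_nX\in V_\omega$ and $n\le 8$, then $m_nX=(\operatorname{tr}X)\lambda_n$. As in [Ma, §2.2],
$$\lambda_2=\frac4c[2],\qquad\lambda_4=\frac{6c[4]+44[2,2]}{c(5c+22)},\qquad\lambda_5=\frac{4c[5]+44[3,2]}{c(5c+22)},$$
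$$c\Delta\lambda_6=8c(5c^2+35c-228)[6]+4(92c^2+427c-748)[4,2]+31c(5c+44)[3,3]+992c[2,2,2].$$

To find $\lambda_8$, write
$$\Delta E\lambda_8=\xi_1[8]+\xi_2[6,2]+\xi_3[5,3]+\xi_4[4,4]+\xi_5[4,2,2]+\xi_6[3,3,2]+\xi_7[2,2,2,2].$$
The operators $L_2,L_3,L_4$ generate all $L_k$ with $k\ge2$, so their equations determine $\lambda_8$. With $R=(2c-1)(7c+68)E$, these equations are
$$\begin{aligned}
10\xi_1+\tfrac c2\xi_2+12\xi_4&=64(5c^2+35c-228)E,\\
8\xi_2+12\xi_4+(c+8)\xi_5+10\xi_6&=32(92c^2+427c-748)E/c,\\
7\xi_3+(\tfrac c2+10)\xi_6&=248(5c+44)E,\\
6\xi_5+(2c+48)\xi_7&=7936E,\\
11\xi_1+(2c+8)\xi_3+21\xi_4+7\xi_5+45\xi_7&=36R,\\
9\xi_2+8\xi_3+14\xi_5+(4c+42)\xi_6+60\xi_7&=396R/c,\\
12\xi_1+18\xi_3+(10c+32)\xi_4+3c\xi_5&=60R,\\
10\xi_2+(5c+32)\xi_5+28\xi_6+(18c+192)\xi_7&=440R/c.
\end{aligned}$$
Substitution verifies the solution
$$\begin{aligned}
\xi_1&=350c^4+7560c^3+19295c^2-299366c-289848,\\
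c\,\xi_2&=2600c^4+48800c^3+32908c^2-739640c-412896,\\
\xi_3&=1855c^3+37238c^2+137488c+288,\\
\xi_4&=840c^3+12603c^2+15426c+90936,\\
\xi_5&=13280c^2+148400c-64128,\\
\xi_6&=11230c^2+174148c+150384,\\
\xi_7&=19680c+30832.
\end{aligned}$$
As a check, at $c=24$ and $p=196883$ the vector $p\lambda_8+\frac1{12}[6,2]$ is the weight $8$ Casimir vector printed in [Ma, §2.2].

**Lemma 1.** *Let $X=\sum a\otimes b\in S^2W$, and let $A_n=\sum a_{-n}b_n$ act on $V_h$. There is a polynomial $F_X(t)=\sum_jF_{X,j}t^j$ with coefficients in $\operatorname{End}V_h$ such that*
$$F_X\Big(\frac{(1-y)^2}y\Big)=(1-y)^4\sum_{n\le h}A_ny^{-n-2},\qquad F_X\Big(\frac{s^2}{1+s}\Big)=\sum_{k\ge0}o(m_kX)s^k.$$

*Proof.* Consider the $V_h\to V_h$ component of $(z-w)^4\sum Y(a,z)Y(b,w)$. It is homogeneous of degree $0$, and its powers of $w$ are bounded below. By locality it is symmetric in $z,w$. So it is a Laurent polynomial in $y=w/z$ invariant under $y\mapsto1/y$, hence a polynomial in $t=(1-y)^2/y$. The second formula is associativity, with $s=(z-w)/w$. ∎

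The second expansion gives
$$\begin{aligned}
F_{X,2}&=o\big((m_4-m_2)X\big),\\
F_{X,3}&=o\big((m_6-3m_4+2m_2)X\big),\\
F_{X,4}&=o\big((m_8-6m_6+13m_4-8m_2)X\big).
\end{aligned}\tag{3}$$
The first expansion shows that $F_{X,3}$ is a linear combination of $A_1,\dots,A_h$ with universal coefficients. For $u\in W$ we have $A_2u=X[u]$ and $A_1u=0$, so it also gives
$$F_{X,4}u=X[u],\qquad F_{X,3}u=4X[u],\qquad F_{X,2}u=A_0u+2X[u].\tag{4}$$

For $j=2,3,4$, replace each $m_nX$ by $\lambda_n$ in the formula (3) for $F_{X,j}$. Let $g_j(h)$ be the eigenvalue of the resulting operator on a primary vector of weight $h$. On such a vector, $o([n_1,\dots,n_k])$ acts by
$$\prod_{i=1}^k(-1)^{n_i}\big((n_i-1)h+n_{i+1}+\dots+n_k\big).$$
Substituting the vectors $\lambda_n$ gives
$$g_2(2)=\frac{176-4c}{c(5c+22)},\qquad g_3(h)=\frac{4h\,\big(248h^2-31(c+4)h+c^2+7c+4\big)}{\Delta},\tag{5}$$
$$g_4(2)=\frac{-20c^4+1008c^3-14598c^2+42460c+206448}{\Delta E}.\tag{6}$$
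For $c=24$ and $p=196883$, the same substitution gives
$$\begin{gathered}
p\,g_2(2)=\tfrac{13865}3,\qquad p\,g_3(h)=2h(62h^2-217h+187),\\
p\,g_4(h)=\tfrac16h(h-3)(26h^2-114h+121).
\end{gathered}\tag{7}$$

## 3. Central charge, simplicity and character

**Proposition 2.** *If $(C_6)$ holds, then $2(c^2-55c+748)\,p=\Delta$. If $(C_8)$ holds, then $(c,p)=(24,196883)$ or $(-44/5,1)$.*

*Proof.* Take $X=I$ in (3) and (4). Under $(C_6)$ we get $p\,g_3(2)=4$, which is the first assertion. Under $(C_8)$ we also get $p\,g_4(2)=1$. By (5) and (6),
$$0=g_3(2)-4g_4(2)=\frac{8c(c-24)(5c+44)(5c-142)}{\Delta E}.$$
The value $c=142/5$ gives $p<0$. ∎

**Proposition 3.** *Suppose $(C_6)$ holds and $c\in\{24,-44/5\}$. Then the form on $V$ is nondegenerate, so $V$ is simple. Moreover, $\dim V_h$ depends only on $c$ and $h$.*

*Proof.* The nonzero roots of $g_3$ are irrational for $c=24$, and are $-1/5$ and $-2/5$ for $c=-44/5$. So $g_3(h)\ne0$ for all integers $h\ge1$.

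Suppose $u\ne0$ has minimal weight $h$ in the radical. Then $h\ge3$, and $u$ is killed by $a_n$ for all $a\in B$ and $n\ge1$. Hence $p\,g_3(h)u=F_{I,3}u=0$, a contradiction.

The dimensions for $h\le2$ follow from Proposition 2. For $h\ge3$, we compute the trace of $F_{I,3}$ on $V_h$ in two ways.

First, $F_{I,3}$ is a universal combination of the $A_n$ with $n\ge1$. By cyclicity of the trace and (1),
$$\operatorname{Tr}_{V_h}A_n=\operatorname{Tr}_{V_{h-n}}\Big(A_n+\tfrac{4pn}cL_0+p\tbinom{n+1}3\Big).$$
Iterating, we see that this trace is determined by $c$ and the $\dim V_j$ with $j<h$.

Second, by (3) and the Poincaré–Birkhoff–Witt theorem, $F_{I,3}$ acts on $V_h$ as $p\,g_3(h)+\sum_{k\ge1}L_{-k}U_k$. Here the $U_k$ are elements of the Virasoro enveloping algebra depending only on $c$ and $h$. We have $\operatorname{Tr}_{V_h}L_{-k}U_k=\operatorname{Tr}_{V_{h-k}}U_kL_{-k}$. Reordering and iterating, we see that these traces are also determined by $c$ and the lower dimensions.

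Since $g_3(h)\ne0$, this determines $\dim V_h$ by induction. ∎

**In Sections 4, 5 and 7 we assume $c=24$ and $(C_6)$.** Then
$$p=196883=47\cdot59\cdot71,$$
and by Proposition 3, $V$ has the character of $V^\natural$.

At $c=24$, the Virasoro vacuum module and the Verma modules of positive weight are irreducible. Also $P_h$ is the orthogonal complement of the descendants in $V_h$. Induction on $h$ therefore shows that $V$ is a direct sum of these irreducible modules, and gives orthogonal decompositions
$$V_h=P_h\oplus\sum_{n\ge1}L_{-n}V_{h-n}.\tag{8}$$
Let $\pi_h:W\otimes W\to P_h$ be $m_h$ followed by the projection to $P_h$. For $h\ge2$, the number $p_h=\dim P_h$ is the coefficient of $q^h$ in $q(j-744)\prod_{n\ge1}(1-q^n)$. Thus $p_2=p$ and
$$\begin{gathered}
p_3=21296876,\qquad p_4=842609326,\qquad p_5=19360062527,\\
p_6=312092484374,\qquad p_7=3898575000125.
\end{gathered}$$

For $a\in W$ and $u\in P_h$ with $h\ge3$, we have
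$$a_nu=0\quad(n\ge h-1),\qquad a_{h-2}u\in W.\tag{9}$$
Indeed, $V_1=0$ and $(\mathbf 1|a_hu)=(a_{-h}\mathbf 1|u)=0$, while $L_2a_{h-2}u$ is a multiple of $a_hu$.

## 4. The Casimir vector of weight 8

By (2), $\kappa_7\in V_\omega$, and $\rho=\kappa_8-p\lambda_8$ is primary. This section shows that $\rho$ does not affect the computations of Section 5. Under $(C_8)$ we have $\rho=0$, so the section is not needed for Theorem A.

The next lemma is closely related to Miyamoto's determination of $C_2(V)$ using Borcherds' Lie algebra [Mi], which suggested it. We give a direct proof.

**Lemma 4.** *$P_6$ is contained in the span of the vectors $a_{-3}u$ and $a_{-4}b$, where $a,b\in W$ and $u\in P_3$.*

*Proof.* Define $r_k:W\otimes P_3\to V_k$ by $r_k(a\otimes u)=a_{3-k}u$. Then $r_0=r_1=0$, and $L_jr_k=(j+k-3)r_{k-j}$ for $j\ge1$. Put
$$\begin{aligned}
\mathcal Z&=\{Z\in W\otimes P_3: r_kZ=0\text{ for }k\le5\},\\
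K^+&=\{X\in S^2W:m_kX=0\text{ for }k\le5\},\\
K^-&=\{X\in\Lambda^2W:m_kX=0\text{ for }k\le4\}.
\end{aligned}$$
The first nonzero $r_kZ$ or $m_kX$ is primary. By (2), the first nonzero $m_kX$ has $k$ even if $X$ is symmetric and $k$ odd if $X$ is antisymmetric. Therefore
$$\begin{aligned}
\dim\mathcal Z&\ge p\,p_3-p_2-p_3-p_4-p_5=4172768671896,\\
\dim K^+&\ge\tbinom{p+1}2-1-p_2-p_4=18538750076,\\
\dim K^-&\ge\tbinom p2-p_3=19360062527.
\end{aligned}$$
These three numbers add up to exactly $p_6+p_7$.

Fix $e\in W$. By (1), the operator $[e_n,a_{l-n}]-\delta_{l,0}\binom{n+1}3(e|a)$ is an affine function of $n$ for each fixed $l$. We use this in three cases.

(a) Let $X=\sum a\otimes b\in K^+$. At $n=1,2,3$, the function $\sum[e_n,a_{-1-n}]b$ takes the values $0$, $-L_{-1}X[e]$ and $e_3m_6X$. So
$$e_3m_6X=-2L_{-1}X[e].\tag{10}$$

(b) Let $X=\sum a\otimes b\in K^-$, and put $v=m_5X\in P_5$. The function $\sum[e_n,a_{-n}]b$ takes the values $0$ and $X[e]$ at $n=1,2$. For $n\ge3$ it equals $e_nm_{n+2}X$. Hence
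$$e_3v=4X[e],\qquad e_5m_7X=20X[e].$$
By (2), $m_6X=\frac12L_{-1}v$. Applying $L_1$ and $L_2$ then verifies that
$$\pi_7X=m_7X-\tfrac1{614}\big(75L_{-1}^2+64L_{-2}\big)v.$$
By (9), $e_5L_{-1}^2v=30e_3v$ and $e_5L_{-2}v=7e_3v$. So $e_5\pi_7X=\frac{744}{307}X[e]$, and $\pi_7$ is injective on $K^-$.

(c) Let $Z=\sum a\otimes u\in\mathcal Z$. For $n\ge2$, the affine function $\sum[e_n,a_{1-n}]u$ equals $e_nr_{n+2}Z$. It vanishes at $n=2,3$, hence identically. So $r_kZ$ is orthogonal to $m_k(W\otimes W)$ for all $k$. It follows from (2) that the primary vector
$$Z'=r_7Z-\tfrac5{12}L_{-1}r_6Z$$
is orthogonal to $m_7(W\otimes W)$, and hence to $\pi_7K^-$. Also, the second difference of $\sum[e_n,a_{-n}]u$ at $n=2,3,4$ gives
$$e_4r_7Z-2e_3r_6Z=3Z[e].\tag{11}$$

Now consider the map
$$\mathcal Z\oplus K^+\to P_6\oplus\big(P_7\cap(\pi_7K^-)^\perp\big),\qquad(Z,X)\mapsto(r_6Z+m_6X,\;Z').$$
Suppose $(Z,X)$ is in its kernel. By (10), $e_3r_6Z\in L_{-1}V_2$. Then also
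$$e_4r_7Z=\tfrac5{12}(L_{-1}e_4+5e_3)r_6Z\in L_{-1}V_2.$$
By (11), $Z[e]\in P_3\cap L_{-1}V_2=0$ for every $e$. So $Z=0$, and then $X=0$ by (10).

The map is thus injective. By (b) and the dimension count it is surjective. Its first component gives the lemma. ∎

**Proposition 5.** *$(v|o(\rho)u)=0$ for all $v\in\pi_4(W\otimes W)$ and $u\in V_4$.*

*Proof.* For $u\in V_h$ and $v\in V_{h'}$, put $\beta(v,u)=(v|\rho_{h-h'}u)$, and call $h+h'$ the total weight. The form $\beta$ is symmetric. Since $\rho$ is primary,
$$\beta(L_{-n}v,u)-\beta(v,L_nu)\ \text{ is a multiple of }\ \beta(v,u).\tag{12}$$

*Step 1: $\beta$ vanishes in total weight at most $7$.* By (8), (12) and induction, we may assume that $u,v$ are primary with $h\le h'$. The case $u=\mathbf 1$ is clear. On $P_h$ we have
$$F_{I,4}=p\,g_4(h)+o(\rho).\tag{13}$$
This operator is the identity on $P_2$ by (4), and zero on $P_3$ by Lemma 1 and (9). By (7), $o(\rho)$ therefore kills $P_2$ and $P_3$.

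It remains to treat $2\le h<h'$. Consider
$$f(z,w)=(z-w)^4\sum_i(v|Y(x_i,z)Y(x_i,w)u).$$
It is symmetric and homogeneous of degree $h'-h$. By (9) applied to $v$, intermediate states of weight $0$ or $1$ do not contribute. So $(zw)^hf$ is a polynomial of degree $h+h'\le7$.

At $z=w$, the function $f$ has the expansion $\sum_k(z-w)^k(v|Y(\kappa_k,w)u)$. The terms with $k\le7$ vanish because $\kappa_k\in V_\omega$. So $(zw)^hf$ is divisible by $(z-w)^8$, and $f=0$. The term $k=8$ now gives $\beta(v,u)=0$.

*Step 2: total weight $8$.* Let $a\in W$. By Step 1, $Y(\rho,z)a$ has no component of weight at most $5$. By skew symmetry, $a_{(j)}\rho=0$ for $j\ge4$. By the commutator formula, for fixed homogeneous $u,v$ the function
$$k\mapsto\beta(a_{-k}v,u)-\beta(v,a_ku)$$
is a polynomial of degree at most $3$.

Let $u,v$ have total weight $8-n$, where $n\ge2$. Take the fourth difference at $k=n-4,\dots,n$ and apply Step 1. We obtain
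$$\beta(a_{-n}v,u)=0\quad(n\ge3),\qquad\beta(a_{-2}v,u)=\beta(v,a_{-2}u)\quad(n=2).$$
By (12), $\beta$ also vanishes in total weight $8$ when one argument is a descendant. Lemma 4 and the first identity thus give $\beta(V_6,V_2)=0$. The second identity then gives $\beta(a_{-2}b,u)=0$ for $a,b\in W$ and $u\in V_4$. Finally, $\pi_4(a\otimes b)$ differs from $a_{-2}b$ by a descendant. ∎

## 5. The operator $\Phi$ and finiteness

Define $\Phi\in\operatorname{End}(W\otimes W)$ by
$$(\Phi(a\otimes b)\,|\,a'\otimes b')=(aa'\,|\,bb').$$
It is self-adjoint and commutes with $\tau$ and with $G$. Put
$$\alpha=\tfrac{13859}3=4620-\tfrac13,\qquad K=\{X\in S^2W:m_2X=0\}.$$
Since $(\omega|\omega)=12$, for $a,b\in W$ we can write
$$ab=\tfrac16(a|b)\,\omega+a*b,\qquad a*b\in W.\tag{14}$$

**Proposition 6.**

1. *$\sum_i(x_ia|x_ib)=\alpha(a|b)$ for $a,b\in W$. That is, $\Phi I=\alpha I$.*
2. *$\Phi(\Phi-282)=0$ on $\Lambda^2W$, and $\Phi$ is not a scalar there.*
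3. *$(\Phi+2)(\Phi-52)=0$ on every $\Phi$-stable subspace of $K$.*

*Proof.* Part 1 follows from the last identity in (4) and from (7).

Let $u,v\in P_h$ with $h\in\{3,4\}$. By (9), the adjoint of $\pi_h$ is given by $\pi_h^*u=\sum x_i\otimes(x_i)_{h-2}u$. By Lemma 1 and (9), $F_{I,h}u=A_{h-2}u$. Hence
$$(\pi_h^*v|\pi_h^*u)=(v|F_{I,h}u).$$
By (7), $p\,g_3(3)=564$ and $p\,g_4(4)=54$. Using (13) and Proposition 5, we find that the operators $T_h=\pi_h^*\pi_h$ satisfy
$$T_3^2=564\,T_3,\qquad T_4^2=54\,T_4 .$$

By (1), $[a_n,a'_{-n}]=[a_0,a'_0]+n(aa')_0+\binom{n+1}3(a|a')$. Taking $n=1,2$ gives, for all $X,X'\in W\otimes W$,
$$\begin{aligned}
(m_3X|m_3X')&=(m_2X|m_2X')+\big((\Phi-\Phi\tau)X\,\big|\,X'\big),\\
(m_4X|m_4X')&=(m_2X|m_2X')+\big((2\Phi-\Phi\tau+1+\tau)X\,\big|\,X'\big).
\end{aligned}$$
If $X\in\Lambda^2W$, then $m_2X=0$ and $m_3X$ is primary, so $T_3X=2\Phi X$. If $X\in K$, then (2) shows that $m_4X$ is primary, so $T_4X=(\Phi+2)X$. This proves both quadratic relations.

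Finally, $\kappa_2=p\omega/6$, so
$$\operatorname{Tr}_{\Lambda^2W}\Phi=\tfrac12\big((\kappa_2|\kappa_2)-p\alpha\big)=30504\,p .$$
Since $\dim\Lambda^2W=98441\,p$, the operator is neither $0$ nor $282$. ∎

**Proposition 7.** *$G$ is finite.*

*Proof.* The group $G$ is linear algebraic. Its Lie algebra consists of skew-adjoint derivations $D$ of $B$ with $D\omega=0$. Given such a $D$, put $X=\sum Dx_i\otimes x_i\in\Lambda^2W$. Consider the alternating form on $W$
$$\psi(a,b)=(\Phi X|a\otimes b)=\sum_i((Dx_i)a|x_ib).$$
The derivation rule and Proposition 6(1) give
$$\psi(a,b)=\sum_i(D(x_ia)|x_ib)-\alpha(Da|b).$$
Expand $x_ia$ in the basis $\omega,x_1,\dots,x_p$ and use invariance of the form:
$$\begin{aligned}
\sum_i(D(x_ia)|x_ib)&=\sum_{i,j}(x_i|x_ja)(x_i|(Dx_j)b)\\
&=\psi(b,a)-\tfrac1{12}\sum_j(\omega|x_ja)(\omega|(Dx_j)b)\\
&=-\psi(a,b)-\tfrac13(Da|b).
\end{aligned}$$
So $\psi(a,b)=-2310(Da|b)$, which says that $\Phi X=2310X$. By Proposition 6(2), $X=0$. Hence $D=0$. ∎

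## 6. A lemma on finite simple groups

This section uses the classification of finite simple groups and two results on character degrees.

**(LS)** The bounds of Landazuri and Seitz [LS] imply the following. Let $S$ be simple of Lie type over $\mathbb F_q$, where $q$ is an odd power of $2$ or $3$ for the Suzuki and Ree groups. Let $\delta$ be the least degree of a nontrivial irreducible character of $S$.

- If $q>9$, then $\delta\ge(q-1)/2$.
- If $q>9$ and $S$ is neither $\mathrm{PSL}_2(q)$ nor a Suzuki group, then $\delta\ge(q^2-1)/2$.
- If $S$ is classical of absolute rank at least $22$, then $\delta>10^6$.

**(R)** By Rasala [R], for $n\ge22$ the irreducible degrees of $S_n$ strictly between $1$ and $n(n-1)(n-2)(n-7)/24$ are
$$n-1,\quad\tfrac{n(n-3)}2,\quad\tfrac{(n-1)(n-2)}2,\quad\tfrac{n(n-1)(n-5)}6,\quad\tfrac{(n-1)(n-2)(n-3)}6,\quad\tfrac{n(n-2)(n-4)}3 .$$
Degree $n-1$ occurs only for the standard representation and its sign twist.

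**Lemma 8.** *Let $S$ be a nonabelian finite simple group with a nontrivial irreducible character $\theta$ of degree at most $p=196883$.*

1. *$|\operatorname{Out}S|$ is coprime to $p$.*
2. *If $\theta(1)=p$, then either $S\cong\mathbb M$, or $S\cong A_{p+1}$ and $\theta$ is the standard character.*

*Proof.* (1) For alternating and sporadic groups and the Tits group, $|\operatorname{Out}S|$ divides $4$. For a group of Lie type, a prime divisor $\ell\ge47$ of $|\operatorname{Out}S|$ must come from field or diagonal automorphisms. So $q\ge2^{47}$, or $S$ is $\mathrm{PSL}_n(q)$ or $\mathrm{PSU}_n(q)$ with $n\ge47$. Both cases contradict (LS).

(2) The order of $S$ is divisible by $47\cdot59\cdot71$. Among the sporadic groups and the Tits group, only $\mathbb M$ qualifies [At].

*Lie type.* Let $\ell\in\{47,59\}$. If $\ell\nmid q^3-q$, then the order of $q$ modulo $\ell$ is divisible by $23$ or $29$. By the order formulae, $S$ is then classical of absolute rank at least $22$, contrary to (LS).

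So $2773=47\cdot59$ divides $q^3-q$. This means
$$q\equiv0,\ \pm1,\ \pm235,\ \pm236\ \text{ or }\ \pm471\pmod{2773}.$$
Since $235$, $236$ and $471$ are not prime powers, $q\ge2302$. By (LS), $S$ is a Suzuki group or $\mathrm{PSL}_2(q)$.

In the Suzuki case $q\ge2^{23}$, because $2$ has order $23$ modulo $47$. This contradicts (LS).

The nontrivial degrees of $\mathrm{PSL}_2(q)$ are among $q$, $q\pm1$ and $(q\pm1)/2$. So $q$ is one of
$$196882,\quad196883,\quad196884,\quad393765,\quad393767=11\cdot35797.$$
None of these is a prime power.

*Alternating groups.* If $S=A_n$, then $n\ge71$, and $\theta$ lies under an irreducible character of $S_n$ of degree $d\in\{p,2p\}$. Since $2p<71\cdot70\cdot69\cdot64/24$, the degree $d$ is on the list (R).

In the two quadratic cases, $8d+9$ or $8d+1$ would be a square. But
$$1255^2<8p+1<8p+9<1256^2,\qquad1774^2<16p+1<16p+9<1775^2.$$
In the three cubic cases, $n\le140$, and the interval $[n-5,n]$ would contain multiples of both $59$ and $71$. This is impossible.

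So $d=n-1$. The standard representation stays irreducible on $A_n$, so $n=p+1$. ∎

## 7. Identification of the Griess algebra

**Proposition 9.** *If $G$ acts irreducibly on $W$, then $G$ has a subgroup isomorphic to $\mathbb M$ that acts irreducibly on $W$.*

*Proof.* The group $G$ is finite by Proposition 7. Every nontrivial normal subgroup has no nonzero fixed vector in $W$, so its fixed space in $B$ is $\mathbb C\omega$.

Let $N$ be a minimal normal subgroup. By Clifford's theorem, $W=W_1\oplus\dots\oplus W_k$, where $W_j$ has $N$-character $\nu\theta_j$ and the $\theta_j$ are distinct $G$-conjugate irreducible characters. Thus
$$k\,\nu\,\theta_1(1)=47\cdot59\cdot71.\tag{15}$$
Duality permutes the $\theta_j$. Since $k$ is odd, it fixes one of them, and hence all. So the $W_j$ are mutually orthogonal and nondegenerate.

Put $\mathcal A=(W\otimes W)^N$. It is the orthogonal sum of the nondegenerate spaces $\mathcal A_j=(W_j\otimes W_j)^N$. It also has a $\Phi$-stable decomposition
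$$\mathcal A=\mathbb CI\oplus\mathcal A^+\oplus\mathcal A^-,$$
where $\mathcal A^+$ consists of traceless symmetric tensors and $\mathcal A^-$ of antisymmetric tensors. For $X\in\mathcal A^+$ we have $m_2X\in B^N=\mathbb C\omega$ and $(m_2X|\omega)=2\operatorname{tr}X=0$. So $\mathcal A^+\subset K$, and Proposition 6 gives
$$\Phi I=\alpha I,\qquad(\Phi+2)(\Phi-52)\mathcal A^+=0,\qquad\Phi(\Phi-282)\mathcal A^-=0.\tag{16}$$

*Step 1: $N$ is not abelian.* Suppose it is. The $\theta_j$ are then real linear characters, so $\mathcal A_j=W_j\otimes W_j$. By (14), $ab=\frac16(a|b)\omega$ for $a,b\in W_j$. Hence
$$(\Phi X|X')=\tfrac13(X|X')\qquad\text{for }X,X'\in\mathcal A_j.$$
So on each of $\mathcal A^-$ and $\mathbb CI\oplus\mathcal A^+$, the trace of $\Phi$ is one third of the dimension.

For $\mathcal A^-$, (16) gives $p(\nu-1)/6\in282\mathbb Z$. Therefore $\nu\equiv1\pmod9$.

The space $\mathbb CI\oplus\mathcal A^+$ has dimension $d=p(\nu+1)/2$, so $d\equiv p\equiv8\pmod9$. Let $f$ be the multiplicity of the eigenvalue $52$. Then
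$$\tfrac d3=\alpha-2(d-1)+54f,\qquad\text{that is,}\qquad7d=13865+162f .$$
Modulo $9$ this reads $2\equiv5$, a contradiction.

*Step 2: $N$ is simple.* Write $N=S_1\times\dots\times S_r$, where the factors are nonabelian simple and are permuted transitively by $G$. Suppose $r\ge2$.

Each $\theta_j$ is an outer product of irreducible characters of the $S_i$. Call the set of $i$ for which the factor is nontrivial the *support* of $\theta_j$. All supports have the same size $\sigma\ge1$.

Since $\theta_j(1)$ is squarefree, the nontrivial factors of $\theta_j$ have distinct degrees. So the stabilizer of $\theta_j$ in $G$ normalizes each $S_i$ in the support. Comparing indices gives $r\mid k$, and in particular $k>1$. By (15), either $\sigma=1$, or $\sigma=2$ and $k=r$ is a prime at least $47$.

Form a graph on $\{1,\dots,k\}$ by joining distinct vertices whose supports meet. If $\sigma=1$, this graph is disconnected. If $\sigma=2$, each $i$ lies in exactly $k\sigma/r=2$ supports, so the graph has valency at most $2$. In both cases there are vertices $j,l$ at distance greater than $2$.

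If $\theta_u$ and $\theta_v$ have disjoint supports, then $\theta_u\theta_v$ is irreducible with support of size $2\sigma$. It does not occur in $B$, so $W_uW_v=0$. Hence $(\Phi\mathcal A_u|\mathcal A_v)=0$. Thus $\Phi$ maps $\mathcal A_u$ into the sum of $\mathcal A_u$ and the $\mathcal A_v$ with $v$ adjacent to $u$.

Let $I_j$ be the component of $I$ in $\mathcal A_j$. By the choice of $j$ and $l$,
$$\big((\Phi+2)(\Phi-52)I_j\,\big|\,I_l\big)=0.$$
But $I_j-I/k\in\mathcal A^+$. By (16), the left side equals $(\alpha+2)(\alpha-52)p/k^2\ne0$, a contradiction.

*Step 3: $N$ acts irreducibly.* Let $C=C_G(N)$. The number $k$ divides $p$. It also divides $|G:NC|$, which divides $|\operatorname{Out}N|$. By Lemma 8(1), $k=1$. Hence $\dim\mathcal A=\nu^2$.

Suppose $C\ne1$. Since $C$ is normal, $B^C=\mathbb C\omega$. For $g\in N$, the vector $\mu(g)=\sum_ix_i\,(gx_i)$ is fixed by $C$. By (14), $\mu(g)=\frac16\chi(g)\omega$, where $\chi$ is the character of $W$. Therefore
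$$\operatorname{Tr}_{W\otimes W}\big(\Phi\circ(g\otimes g)\big)=(\mu(g)|\mu(g))=\tfrac13\chi(g)^2 .$$
Averaging over $N$ gives $\operatorname{Tr}_{\mathcal A}\Phi=\nu^2/3$. By (16), this trace lies in $\alpha+\mathbb Z$. So $\nu^2\equiv2\pmod3$, which is impossible.

Thus $C=1$, and $G/N$ embeds in $\operatorname{Out}N$. The ratio $\nu=\chi(1)/\theta_1(1)$ divides $|G:N|$ [I, Corollary 11.29]. By Lemma 8(1), $\nu=1$.

*Step 4: $N\cong\mathbb M$.* Otherwise, by Lemma 8(2), $W$ is the standard module of $N\cong A_{p+1}$. Then $\Lambda^2W$ is irreducible, so $\Phi$ is a scalar on it. This contradicts Proposition 6(2). ∎

**Proposition 10.** *If $G$ acts irreducibly on $W$, then $B\cong V_2^\natural$ as algebras.*

*Proof.* The Monster has exactly one irreducible representation of degree $196883$. Its symmetric square is the sum of irreducible representations of degrees
$$1,\qquad196883,\qquad842609326,\qquad18538750076$$
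(see [At, N]). So its invariant bilinear form and its invariant commutative product are each unique up to a scalar.

By Proposition 9, we can identify $W$ isometrically and $\mathbb M$-equivariantly with its counterpart in $V_2^\natural$. In the notation of (14), we then have $a*b=\gamma\,(a*^\natural b)$ for some $\gamma\in\mathbb C$. Proposition 6(1) gives
$$\sum_i(x_i*a|x_i*b)=(\alpha-\tfrac13)(a|b),$$
and the same identity holds for $*^\natural$. So $\gamma^2=1$. Replacing the identification by its negative if necessary, we obtain $\gamma=1$. Extending by $\omega\mapsto\omega$ gives an isomorphism of algebras. ∎

## 8. Proofs of the main results

**Proof of Theorem B.** Part 1 is Proposition 7.

Suppose $G$ acts irreducibly on $W$. By Proposition 3, $V$ is simple and has the character of $V^\natural$. By Proposition 10, $V_2\cong V_2^\natural$. So $V\cong V^\natural$ by [DGL, Theorem 2]. Conversely, the Monster acts irreducibly on $W$ when $V=V^\natural$ [FLM]. This proves part 2.

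Now let $V$ be of class $\mathcal S^6$ with $c=24$. Let $H$ be the image of $\operatorname{Aut}V$ in $G$. It is finite, so we can argue as in [TV, §5].

If $X\in S^2W$ is $H$-invariant, then $m_nX=(\operatorname{tr}X)\lambda_n$ for $n\le6$. By (3) and (4),
$$4X[u]=(\operatorname{tr}X)\,g_3(2)\,u\qquad(u\in W).$$
So $X\in\mathbb CI$.

A finite subgroup of $O(W)$ preserves a real form $W_{\mathbb R}$ on which the form is positive definite. The orthogonal projection onto an $H$-submodule of $W_{\mathbb R}$ is a symmetric invariant tensor, hence a scalar. So $W_{\mathbb R}$ is irreducible. Its dimension is odd, so it is absolutely irreducible. Part 2 now gives $V\cong V^\natural$. ∎

**Proof of Theorem A.** We first check the two examples. The VOA $V^\natural$ is of class $\mathcal S^{11}$. The VOA $L=L(-22/5,0)$ has graded dimension
$$\phi(q)=\prod_{n\ge0}\frac1{(1-q^{5n+2})(1-q^{5n+3})}.$$
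The subspace of $L\otimes L$ fixed by the flip has graded dimension $\frac12\big(\phi(q)^2+\phi(q^2)\big)$. In weights $0,\dots,10$ its dimensions are
$$1,\ 0,\ 1,\ 1,\ 2,\ 2,\ 4,\ 4,\ 7,\ 8,\ 12.$$
These are the numbers of partitions into parts at least $2$. They are also the dimensions of the Virasoro subalgebra, because at $c=-44/5$ the vacuum Kac determinant is nonzero through weight $10$ [Ma, §1.2]. So $L\otimes L$ is of class $\mathcal S^{10}$.

Conversely, let $V$ be of class $\mathcal S^8$. By Proposition 2, $c=24$ or $c=-44/5$. If $c=24$, Theorem B gives $V\cong V^\natural$.

If $c=-44/5$, then $W=\mathbb Cx$. Since $x$ is not invariant, some automorphism sends $x$ to $-x$. So $x^2\in\mathbb C\omega$, and therefore $x^2=\frac4c(x|x)\omega$. Rescale $x$ so that $x^2=\omega/2$. Then $\omega/2+x$ and $\omega/2-x$ are commuting Virasoro vectors, each of central charge $-22/5$.

The subVOA they generate has $L\otimes L$ as its simple quotient. By Proposition 3, $V$ and $L\otimes L$ have the same graded dimension. Hence $V\cong L\otimes L$. ∎

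**Proof of Corollary C.** Part 1 follows from Theorems A and B, since both algebras in Theorem A are of class $\mathcal S^{10}$.

In part 2, $V$ is simple with character $j-744$ [Z]. So the standing assumptions and the decomposition (8) hold. By Theorem B it suffices to verify $(C_6)$. We use the known cusp form argument; see [DM] and [Ma, §4.1].

Let $v\in P_k$ with $2\le k\le6$. By Zhu's theorem [Z], $\operatorname{Tr}_Vo(v)q^{L_0-1}$ is modular of weight $k$ for $\mathrm{SL}_2(\mathbb Z)$. It vanishes at the cusp because $o(v)\mathbf 1=0$ and $V_1=0$. As $k<12$, it is zero. In particular $\operatorname{Tr}_Bo(v)=0$.

Skew symmetry gives $o(v)a=(-1)^ka_{k-2}v$ for $a\in B$. Therefore $(\omega|o(v)\omega)=0$ and
$$0=\operatorname{Tr}_Bo(v)=(-1)^k(v|\kappa_k).$$
By (2) and induction on $k$, the vector $\kappa_k-p\lambda_k$ is primary. It is orthogonal to $P_k$, so it is zero by (8). This proves $(C_6)$. ∎
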